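\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\tR}{\widetilde R}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\hgt}{ht}

\begin{document}
\title{Koszul duality as a half-turn:\\ nonnegativity of the complete $\mathbf{cd}$-index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
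The Euler form of the extension algebra of Verma modules, and its analogue for an arbitrary Coxeter group, is encoded by the complete $\bc\bd$-index of Billera and Brenti. We prove their conjecture that this polynomial has nonnegative coefficients for every Bruhat interval in every Coxeter group. Each coefficient is shown to count explicit paths in the Bruhat graph. The proof replaces a self-dual Koszul algebra, which need not exist, by a circle of Koszul algebras on which Koszul duality is the antipodal map.
\end{abstract}

\section{Introduction}

Standard and costandard modules over a quasi-hereditary algebra form two dual exceptional collections. Following an idea of Ovsienko, Drozd and Mazorchuk \cite{DM} found a class of algebras for which this duality is a Koszul duality. For example, the extension algebra of Verma modules in the principal block of category $\mathcal O$ is Koszul and self-dual in rank at most two. In general this algebra is much more complicated, and its dimensions are not given by its Euler form \cite{Bo,KM}. The Euler form, however, makes sense for every Coxeter group. It is the matrix $\tR(u)$ of Kazhdan--Lusztig $\tR$-polynomials, and the duality gives $\tR(u)\tR(-u)=1$. This is the equation satisfied by the Hilbert matrix of a self-dual Koszul algebra. One may ask whether $\tR(u)$ also satisfies the \emph{inequalities} which such an algebra would impose.

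The question has a precise and well-known form. Billera and Brenti \cite{BB} attached to each Bruhat interval $[x,y]$ a polynomial $\Psi_{x,y}$ in two noncommuting variables $\bc,\bd$, the \emph{complete $\bc\bd$-index}. It is built from $\tR(u)$, it determines the Kazhdan--Lusztig polynomial $P_{x,y}$, and its part of top degree is the usual $\bc\bd$-index of the poset $[x,y]$. They conjectured that all its coefficients are nonnegative; see also \cite{Bi}. In top degree this follows from Karu's theorem on Gorenstein* posets \cite{K1}. In lower degrees it was proved for monomials containing at most one $\bd$ \cite{K2}, for monomials $\bd\bc^i\bd\bc^j$ \cite{FH}, and for some special groups \cite{Bl}.

In this paper we prove the conjecture in full. Moreover, we show that the coefficient of any monomial in $\Psi_{x,y}$ is the number of Bruhat paths from $x$ to $y$ which satisfy an explicit rule (Theorem~\ref{main}). In top degree this is a combinatorial rule for the usual $\bc\bd$-index of a Bruhat interval. The theorem holds separately for each flipclass in the sense of \cite{EM}. We note that $\Psi_{x,y}$ depends only on the poset $[x,y]$, by the combinatorial invariance theorem of \cite{O}, but we do not use this.

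The obvious approach fails. A self-dual Koszul algebra with Hilbert matrix $\tR(u)$ would give the result (Proposition~\ref{selfdual}), but there is none already for $S_4$. Instead we project the roots to a plane and order them by a rotating linear function. Each direction gives a monomial Koszul algebra with Hilbert matrix $\tR(u)$, and opposite directions give Koszul dual algebras. The difference between a module and its dual then splits into the changes which occur during a half-turn. In the case we need, all these changes have the same sign.

Several ingredients come from earlier work. Our operators $C$ and $D$ are numerical versions of Karu's operations on sheaves \cite{K1,EK}. The idea of describing the coefficients by flips of paths is due to Karu \cite{K2}, who compared two opposite orders and obtained a formula under an unproved ``flip condition''. The sweeping arguments for polytopes of Stanley \cite{St} and Lee \cite{Le} were a further guide. Our sequence of orders is an allowable sequence in the sense of Goodman and Pollack \cite{GP}. The new point is to carry the whole circle of orders through the induction.

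Section~\ref{s2} fixes the notation and recalls the facts we use. Section~\ref{s3} expresses the $\bc\bd$-index through Koszul duality and treats self-dual algebras. The main theorem is stated and proved in Section~\ref{s4}. Section~\ref{s5} applies it to descent statistics, to lower intervals and to Chow polynomials.

\section{Some generalities}\label{s2}

\subsection{Labelled graphs}\label{s21}

Let $\Gamma$ be a finite acyclic directed graph. Suppose that each edge $e$ has a label $\la(e)$ in a totally ordered set, and that consecutive edges have distinct labels. The \emph{descent word} of a path $e_1\cdots e_n$, $n\ge1$, is the word of length $n-1$ whose $i$-th letter is $\ba$ if $\la(e_i)\prec\la(e_{i+1})$, and $\bb$ otherwise. Let $\Psi_{x,y}\in\Z\langle\ba,\bb\rangle$ be the sum of the descent words of all nonempty paths from $x$ to $y$. We put
\[
\bc=\ba+\bb,\qquad \bd=\ba\bb+\bb\ba .
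\]
These elements freely generate a subring $\Z\langle\bc,\bd\rangle$.

Let $H(u)$ be the matrix whose $(x,y)$-entry is $\sum u^n$, summed over the increasing paths $e_1\cdots e_n$ from $x$ to $y$, $n\ge0$. Write $\ba=(\ba-\bb)+\bb$ in every descent word and cut the paths at the letters $\bb$. This gives the following formula for the matrix $\Psi=(\Psi_{x,y})$:
\begin{equation}\label{psi}
\Psi=\rho+\rho\bb\rho+\rho\bb\rho\bb\rho+\cdots,\qquad
\rho=\frac{H(u)-1}{u}\Big|_{u=\ba-\bb}.
\end{equation}
In particular, $\Psi$ depends only on $H$.

For an edge $e$, let $h_e(u)$ be the row vector whose $y$-entry is $\sum u^{n-1}$, summed over the increasing paths $e_1\cdots e_n$ which have $e_1=e$ and end at $y$. Define $H^-$ and $h_e^-$ in the same way, using decreasing paths.

\begin{lemma}\label{cancel}
We have $H(-u)H^-(u)=1$ and $h_e(-u)H^-(u)=h_e^-(u)$.
\end{lemma}

\begin{proof}
The products count paths which are cut into an increasing part followed by a decreasing part. A nonempty path which admits such a cut admits exactly two, just before and just after its largest label. They contribute with opposite signs. In the second product the increasing part must be nonempty, so each decreasing path starting with $e$ survives once.
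\end{proof}

\subsection{Bruhat graphs}\label{s22}

Let $(W,S)$ be a Coxeter system with length function $\ell$ and its standard root system. Every Bruhat interval lies in a parabolic subgroup of finite rank, so we assume that $S$ is finite. Let $\hgt$ be the linear function equal to $1$ on all simple roots. The \emph{Bruhat graph} has an edge $z\to s_\beta z$ with label $\beta$ for each positive root $\beta$ such that $\ell(s_\beta z)>\ell(z)$. Thus, at a vertex $z$,
\begin{equation}\label{sep}
\hgt(z^{-1}\beta)<0\ \text{ for incoming labels }\beta,\qquad
\hgt(z^{-1}\beta)>0\ \text{ for outgoing labels }\beta .
\end{equation}
We use two theorems of Dyer.

\begin{enumerate}[(D1)]
\item Let $\Pi$ be the plane spanned by two distinct positive roots. The reflections in the roots of $\Pi$ generate a dihedral Coxeter group $W'$. Its positive roots are the positive roots in $\Pi$, and its simple roots are the two extreme ones. If $z_0$ is the shortest element of a coset $W'z$, then $w\mapsto wz_0$ is an isomorphism of labelled graphs from the Bruhat graph of $W'$ to the subgraph induced on $W'z$. See \cite{D1}.
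\item Order the positive roots by the values of a linear function on the points $\beta/\hgt(\beta)$, breaking ties lexicographically. This is a reflection order. For every reflection order, the matrix $H(u)$ of the Bruhat graph is the matrix $\tR(u)$ of $\tR$-polynomials. See \cite{D2} and \cite[Chapter 5]{BjB}.
\end{enumerate}

For $x<y$, the polynomial $\Psi_{x,y}$ defined by a reflection order is the \emph{complete $\bc\bd$-index} of \cite{BB}. When $W$ is a Weyl group, let $\Delta_w$ be the graded Verma module of highest weight $w\cdot0$. Then
\[
\sum_{i,j}(-1)^iq^j\dim\Ext^i(\Delta_y,\Delta_x)_j=\tR_{x,y}(q-q^{-1}),
\]
see \cite{KM}. So $\Psi$ is an invariant of the Euler form of the extension algebra of standard modules.

\subsection{Koszul algebras and modules}\label{s23}

Let $Q$ be a finite acyclic quiver, let $\Bbbk$ be an infinite field, and let $V$ be the span of the arrows. Tensor products are taken over the span of the vertices. The dual of a quadratic algebra $E=\Bbbk Q/(R)$ is $E^!=\Bbbk Q/(R^\perp)$, where the paths are taken to be orthonormal. We call $E$ \emph{self-dual} if there is a graded isomorphism $E^!\cong E$ which fixes all vertices.

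Suppose that $E$ is Koszul, with Hilbert matrix $H(u)$. A finite-dimensional graded right module $M$ is \emph{Koszul} if $\Tor_i(M,E_0)$ lies in degree $i$ for all $i$. Write $h_M(u)$ for its Hilbert series, a row vector indexed by the vertices. The following facts are standard \cite[Chapter 2]{PP}.
\begin{itemize}
\item A Koszul module has the form $M=(M_0\otimes E)/(U)$ with $U\subset M_0\otimes V$. The $E^!$-module $M^!=(M_0^*\otimes E^!)/(U^\perp)$ is Koszul, and $M^!_i\cong\Tor_i(M,E_0)^*$ naturally in $M$.
\item We have $h_{M^!}(-u)H(u)=h_M(u)$. If $E$ is self-dual, then $H(-u)H(u)=1$.
\item The truncation $M_{\ge1}$, shifted so as to start in degree $0$, is Koszul.
\end{itemize}

The increasing paths of a labelled graph form a basis of a quadratic monomial algebra. This algebra is Koszul, and its dual is the algebra of decreasing paths.

\section{Basic properties of self-dual Hilbert matrices}\label{s3}

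In this section $H(u)$ is a matrix over $\Z[u]$ such that $H(u)-1$ is strictly upper triangular and divisible by $u$, and
\[
H(u)H(-u)=1 .
\]
We define $\Psi$ by \eqref{psi}. For a row vector $h$ over $\Z[u]$, put
\[
h^!(u)=h(-u)H(u),\qquad Ch=\frac{h(u)-h(0)}{u},\qquad Dh=C\big((Ch)^!\big)-CCh .
\]
Let $h^x$ be the row of $(H(u)-1)/u$ with index $x$. For a monomial $w=w_1\cdots w_k$ in $\bc,\bd$, put $T_w=T_{w_k}\cdots T_{w_1}$, where $T_\bc=C$ and $T_\bd=D$.

\begin{proposition}\label{calc}
The entries of $\Psi$ lie in $\Z\langle\bc,\bd\rangle$. The coefficient of $w$ in $\Psi_{x,y}$ is the $y$-entry of $(T_wh^x)(0)$.
\end{proposition}

\begin{proof}
Let the bar denote the ring automorphism which exchanges $\ba$ and $\bb$. The matrix $\Psi$ is the unique strictly upper triangular solution of $\Psi=\rho(1+\bb\Psi)$. Equivalently, it is the unique such solution of
\begin{equation}\label{eqn}
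1+\ba\Psi=H(\ba-\bb)(1+\bb\Psi).
\end{equation}
Since $H(\bb-\ba)=H(\ba-\bb)^{-1}$, the matrix $\overline\Psi$ also satisfies \eqref{eqn}. Hence $\overline\Psi=\Psi$.

Put $\Psi(h)=h(\ba-\bb)(1+\bb\Psi)$. Then $\Psi(h^x)$ is the $x$-th row of $\Psi$. By \eqref{eqn} and the definition of $C$,
\begin{equation}\label{rec}
\Psi(h^!)=\overline{\Psi(h)},\qquad
\Psi(h)=h(0)+\bb\,h(0)\Psi+(\ba-\bb)\Psi(Ch).
\end{equation}
For $A,B\in\Z\langle\bc,\bd\rangle$ we have
\begin{align}
(\ba-\bb)(A+\bb B)&=\bc A+\bd B-\bb(2A+\bc B),\label{id1}\\
\overline{A+\bb B}-(A+\bb B)&=(\ba-\bb)B.\label{id2}
\end{align}
By \eqref{id2}, an expression $A+\bb B$ determines $A$ and $B$, and it is bar-invariant only if $B=0$.

We claim that $\Psi(h)=A(h)+\bb B(h)$ for vectors $A(h),B(h)$ over $\Z\langle\bc,\bd\rangle$, and that the entries of $\Psi$ lie in this ring. We prove both claims degree by degree. If they hold in degrees less than $n$, then the first holds in degree $n$ by \eqref{rec} and \eqref{id1}. The second then holds in degree $n$, because the rows $\Psi(h^x)$ are bar-invariant. The same formulas give
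\[
A(h)=h(0)+\bc A(Ch)+\bd B(Ch).
\]
The vectors $(Ch)^!$ and $Ch$ have the same constant term. So \eqref{id2} and \eqref{rec} give
\[
(\ba-\bb)B(Ch)=\Psi\big((Ch)^!\big)-\Psi(Ch)=(\ba-\bb)\Psi(Dh).
\]
Thus $B(Ch)=\Psi(Dh)$. This vector has entries in $\Z\langle\bc,\bd\rangle$, so it equals $A(Dh)$. Therefore
\[
A(h)=h(0)+\bc A(Ch)+\bd A(Dh).
\]
Iterating this formula from $h=h^x$ proves the proposition.
\end{proof}

To prove nonnegativity, it is thus enough to find a set of nonnegative vectors which contains all $h^x$ and is stable under $C$ and $D$. The next proposition does this by carrying the argument of \cite{K1,EK} over to Koszul algebras. It explains the operator $D$, but is not needed for the main theorem.

\begin{proposition}\label{selfdual}
Let $H$ be the Hilbert matrix of a self-dual Koszul algebra $E$ whose quiver is acyclic and has no multiple arrows. Then all $\bc\bd$-coefficients of $\Psi$ are nonnegative.
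\end{proposition}

\begin{proof}
The Hilbert series of Koszul modules include all $h^x$ and form a set stable under $C$. We show that it is stable under $D$. Fix an isomorphism $E^!\cong E$ as in the definition. It multiplies each arrow $z\to y$ by a scalar $\epsilon_{zy}\ne0$. We use it to regard $E^!$-modules as $E$-modules.

Let $M$ be Koszul, and let $N$ and $F$ be the shifted truncations of $M$ and $M_0\otimes E$. The module $F$ has generators $M_0\otimes V$ and relations $M_0\otimes R$. Hence any linear maps $t_z\colon M_0^*1_z\to M_01_z$ induce a homomorphism $F^!\to F$. Composing with the surjection $F\to N$ and its dual, we obtain
\[
\varphi\colon N^!\longrightarrow F^!\longrightarrow F\longrightarrow N .
\]
Choose bases and take the $t_z$ diagonal. In degree $0$, at a vertex $y$, the matrix of $\varphi$ is $P\Theta P^{\mathsf T}$. Here $P$ has full row rank and $\Theta=\bigoplus_{z\to y}\epsilon_{zy}t_z$. As there are no multiple arrows, the diagonal entries of $\Theta$ are independent variables. By the Cauchy--Binet formula, $\det(P\Theta P^{\mathsf T})$ is a nonzero polynomial in them.

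So for generic $t_z$ the map $\varphi$ is bijective in degree $0$. Then $\varphi$ and its dual are both surjective. The latter means that $\varphi$ is injective on each $\Tor_i(-,E_0)$. The long exact sequence now shows that $\Tor_i(\ker\varphi,E_0)$ lies in degree $i+1$. Hence the shift of $\ker\varphi$ is Koszul. Its Hilbert series is $(h_{N^!}-h_N)/u=Dh_M$.
\end{proof}

Karu's theorem corresponds to the incidence algebra of a Gorenstein* poset. The next two examples show why the Bruhat graph needs a different argument.

\begin{example}\label{ex1}
For $W=S_4$ there is no self-dual quadratic algebra with Hilbert matrix $\tR(u)$. Its quiver would be the Bruhat graph. Two vertices joined by a path of length two are joined by exactly two such paths, and there would be one relation between them. By self-duality this relation is not monomial, so the two paths are proportional.

There are ten paths of length three from $1234$ to $3421$. Their pairs of inner vertices are the pairs of neighbours in the cyclic sequence
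\[
2134,\ 3124,\ 1324,\ 1423,\ 1243,\ 3241,\ 3214,\ 3412,\ 1432,\ 2431 .
\]
So all ten paths would be proportional. But $\tR_{1234,\,3421}=u^5+2u^3$.
\end{example}

\begin{example}\label{ex2}
It is not enough that a Koszul algebra and its dual have the same Hilbert matrix. Label the Hasse diagram of the Boolean lattice of rank $3$ so that its six maximal chains, in cyclic order, have the labels
\[
(3,4,5),\quad(7,6,5),\quad(7,8,9),\quad(10,0,9),\quad(10,11,1),\quad(3,2,1).
\]
Every interval has equally many increasing and decreasing paths, so $H=H^-$. However, the sum of the descent words of the maximal chains is $2\bc^2-\bd$. Thus the extension of the Billera--Brenti conjecture to all balanced linear labellings, proposed in \cite{ER}, is false.
\end{example}

\section{Main theorem}\label{s4}

In this section $\Gamma$ is a finite acyclic directed graph whose labels $\la(e)$ are points of $\R^2$. Let $X$ be the finite set of all labels.

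\begin{definition}\label{flip}
We call $\la$ a \emph{flip labelling} if the following hold.
\begin{enumerate}[(F1)]
\item For every vertex $z$ and every line $L$, the incoming labels at $z$ which lie on $L$ and the outgoing labels at $z$ which lie on $L$ are contained in two disjoint rays of $L$.
\item We are given an involution $ee'\mapsto\hat e\hat e'$ of the set of paths of length two, called the \emph{flip}. It preserves both endpoints, and the labels of $e,e',\hat e,\hat e'$ lie on one line. If this line is ordered so that $\la(e)<\la(e')$, then
\[
\la(\hat e')<\la(\hat e)\qquad\text{and}\qquad\la(\hat e')\le\la(e').
\]
\end{enumerate}
A \emph{flipclass} is an equivalence class of paths under flips of two consecutive edges.
\end{definition}

By (F1), consecutive edges have distinct labels. For $\theta\in\R$ put $v_\theta=(\cos\theta,\sin\theta)$. Define a total order on $X$ by
\[
p\prec_\theta p'\iff\langle p'-p,v_{\theta-\varepsilon}\rangle>0\ \text{ for all small }\varepsilon>0 .
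\]
Then $\prec_{\theta+\pi}$ is opposite to $\prec_\theta$. We say that $p$ and $p'$ \emph{tie} at $\theta$ if $\langle p'-p,v_\theta\rangle=0$. Two distinct points tie at exactly one angle in $[\theta,\theta+\pi)$.

\begin{definition}\label{good}
Let $w$ be a monomial in $\bc,\bd$ of degree $n-1$, where $\deg\bc=1$ and $\deg\bd=2$. We define when a path $e_1\cdots e_n$ with labels $\la_1,\dots,\la_n$ is \emph{$(w,\theta)$-good}.
\begin{itemize}
\item If $w=1$, every edge is good.
\item If $w=w'\bc$, we require that $\la_{n-1}\prec_\theta\la_n$ and that $e_1\cdots e_{n-1}$ be $(w',\theta)$-good.
\item If $w=w'\bd$, let $\hat\la$ be the second label of the flip of $e_{n-2}e_{n-1}$. Let $\theta'\in[\theta,\theta+\pi)$ be the angle at which $\la_{n-2}$ and $\la_{n-1}$ tie. We require that
\[
\la_{n-2}\prec_\theta\la_{n-1},\qquad\hat\la\prec_\theta\la_n\prec_\theta\la_{n-1},
\]
and that $e_1\cdots e_{n-2}$ be $(w',\theta')$-good.
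\end{itemize}
\end{definition}

\begin{theorem}[Main Theorem]\label{main}
Let $\Gamma$ have a flip labelling.
\begin{enumerate}[(i)]
\item The matrices $H$ and $\Psi$ defined by $\prec_\theta$ do not depend on $\theta$, and the entries of $\Psi$ lie in $\Z\langle\bc,\bd\rangle$.
\item For every $\theta$, the coefficient of $w$ in $\Psi_{x,y}$ is the number of $(w,\theta)$-good paths from $x$ to $y$.
\item The sum of the descent words over any single flipclass of nonempty paths lies in $\Z\langle\bc,\bd\rangle$. Its coefficient of $w$ is the number of $(w,\theta)$-good paths in that class.
\item The Bruhat graph of any Bruhat interval in any Coxeter group has a flip labelling with $H=\tR$.
\end{enumerate}
In particular, the complete $\bc\bd$-index of every Bruhat interval has nonnegative coefficients.
\end{theorem}

We divide the proof into four propositions. The first three lift the operations of Section~\ref{s3} to families of functions on edges. The fourth deals with Bruhat graphs.

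The classes of points of $X$ which tie at $\theta$ are the \emph{blocks} at $\theta$. Each block lies on a line. Call $\theta$ \emph{critical} if some block has more than one point. We write $\theta+$ for an angle slightly larger than $\theta$. Passing from $\prec_\theta$ to $\prec_{\theta+}$ reverses every block and keeps the order of the blocks.

A \emph{family} $f$ consists of integer functions $f_\theta$ on the set of edges, for $\theta\in\R$. We require $f_\theta$ to be $2\pi$-periodic and left continuous in $\theta$, and constant between consecutive critical angles. Let $[p]$ be the unit mass at $p\in X$. For a vertex $z$, define a signed measure on $X$ by
\[
\mu^f_\theta(z)=\sum_{e\text{ ends at }z}f_\theta(e)\,[\la(e)].
\]
We call $f$ \emph{coherent} if the following hold for every $\theta$.
\begin{enumerate}[(C1)]
\item If two edges start at the same vertex and their labels tie at $\theta$, then $f_\theta$ takes the same value on them.
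\item For every vertex $z$, the measures $\mu^f_\theta(z)$ and $\mu^f_{\theta+}(z)$ give the same mass to each block at $\theta$.
\end{enumerate}
Coherent families form an abelian group. It contains the constant family $f^x$ which is $1$ on the edges starting at $x$ and $0$ on all other edges. Define
\[
f^!_\theta=f_{\theta+\pi},\qquad
(Cf)_\theta(e')=\sum_{\substack{ee'\text{ is a path}\\ \la(e)\prec_\theta\la(e')}}f_\theta(e),\qquad
Df=C\big((Cf)^!\big)-CCf .
\]

\begin{proposition}\label{jump}
If $f$ is coherent, then so are $f^!$, $Cf$ and $Df$. Moreover,
\begin{equation}\label{eqjump}
\mu^{Cf}_{\theta+}(y)-\mu^{Cf}_\theta(y)=\sum f_\theta(e)\big([\la(\hat e')]-[\la(e')]\big).
\end{equation}
Here the sum is over the paths $ee'$ ending at $y$ whose two labels tie at $\theta$ and satisfy $\la(e)\prec_\theta\la(e')$.
\end{proposition}

\begin{proof}
The blocks at $\theta$ and at $\theta+\pi$ coincide, so $f^!$ is coherent.

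Let $e'$ start at $z$, and let $L$ be the block of $\la(e')$ at $\theta$. By (F1), the incoming labels at $z$ which lie in $L$ either all precede, or all follow, the outgoing ones in the order $\prec_\theta$. Put $\kappa=1$ in the first case and $\kappa=0$ in the second. Let $m$ be the mass of $L$ under $\mu^f_\theta(z)$, and let $m'$ be the total mass of the blocks preceding $L$. Using (C2) for the second equality, we have
\[
(Cf)_\theta(e')=m'+\kappa m,\qquad (Cf)_{\theta+}(e')=m'+(1-\kappa)m .
\]
The first value depends only on $z$ and $L$. This proves (C1) for $Cf$.

The difference of the two values is $(1-2\kappa)m$. Summing over the edges $e'$ which end at $y$, we get
\[
\mu^{Cf}_{\theta+}(y)-\mu^{Cf}_\theta(y)=\sum\pm f_\theta(e)\,[\la(e')].
\]
This sum is over all paths $ee'$ ending at $y$ whose labels tie at $\theta$. The sign is minus for increasing paths and plus for decreasing ones. By (F2), the flip matches the increasing paths in this sum with the decreasing ones, and the four labels of a matched pair lie in one block. The edges $e$ and $\hat e$ start at the same vertex, so $f_\theta(\hat e)=f_\theta(e)$ by (C1). This proves \eqref{eqjump}.

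Each term of \eqref{eqjump} gives mass zero to every block, so (C2) holds for $Cf$. The coherence of $Df$ follows from its definition.
\end{proof}

The next proposition is the source of positivity.

\begin{proposition}\label{pos}
If $f$ is coherent, then
\begin{equation}\label{eqD}
(Df)_\theta(e'')=\sum f_{\theta'}(e).
\end{equation}
Here the sum is over the paths $ee'e''$ such that
\[
\la(e)\prec_\theta\la(e'),\qquad\la(\hat e')\prec_\theta\la(e'')\prec_\theta\la(e'),
\]
the path $\hat e\hat e'$ is the flip of $ee'$, and $\theta'\in[\theta,\theta+\pi)$ is the angle at which $\la(e)$ and $\la(e')$ tie.
\end{proposition}

\begin{proof}
Let $e''$ start at $y$. By definition, $(Df)_\theta(e'')$ is the mass of the set $\{p:p\prec_\theta\la(e'')\}$ under the measure $\mu^{Cf}_{\theta+\pi}(y)-\mu^{Cf}_\theta(y)$. This measure is the sum of the jumps \eqref{eqjump} over all critical angles in $[\theta,\theta+\pi)$.

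The labels of a path $ee'$ tie at exactly one such angle $\theta'$. The path is increasing for $\prec_{\theta'}$ if and only if it is increasing for $\prec_\theta$. Therefore
\[
\mu^{Cf}_{\theta+\pi}(y)-\mu^{Cf}_\theta(y)=
\sum_{\substack{ee'\text{ ends at }y\\ \la(e)\prec_\theta\la(e')}}
f_{\theta'}(e)\big([\la(\hat e')]-[\la(e')]\big).
\]
In every term we have $\la(\hat e')\preceq_\theta\la(e')$ by (F2). Also $\la(e'')$ differs from both of these labels, by (F1). So the term contributes $f_{\theta'}(e)$ if $\la(e'')$ lies between them, and zero otherwise.
\end{proof}

For a family $f$, put $h_\theta(f)=\sum_ef_\theta(e)h_e(u)$, where $h_e$ is defined as in Subsection~\ref{s21} using $\prec_\theta$. The coefficient of $u^k$ in the $y$-entry of $h_\theta(f)$ is the total mass of $\mu^{C^kf}_\theta(y)$.

\begin{proposition}\label{lift}
For a coherent family $f$, the vector $h(f)=h_\theta(f)$ does not depend on $\theta$. The matrix $H$ does not depend on $\theta$, and $H(u)H(-u)=1$. In the notation of Section~\ref{s3},
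\[
h(f^x)=h^x,\qquad h(Cf)=Ch(f),\qquad h(f^!)=h(f)^!,\qquad h(Df)=Dh(f).
\]
\end{proposition}

\begin{proof}
All $C^kf$ are coherent. By (C2), the total mass of $\mu^{C^kf}_\theta(y)$ is independent of $\theta$. This proves the first claim and the formula for $h(Cf)$.

The $x$-th row of $H-1$ is $u\,h_\theta(f^x)$. So $H$ is independent of $\theta$, and $h(f^x)=h^x$. Comparing $\theta$ with $\theta+\pi$ gives $H^-=H$. Lemma~\ref{cancel} now gives $H(-u)H(u)=1$ and
\[
h(f)^!=\sum_ef_\theta(e)h_e^-(u)=h_{\theta+\pi}(f^!).
\]
The formula for $h(Df)$ follows from the previous two formulas.
\end{proof}

Statement (i) follows from Propositions~\ref{lift} and~\ref{calc} and formula \eqref{psi}. The same propositions show that the coefficient of $w$ in $\Psi_{x,y}$ is the sum of $(T_wf^x)_\theta(e)$ over the edges $e$ ending at $y$. Now use induction on $w$, with the definition of $C$ for the letter $\bc$ and formula \eqref{eqD} for the letter $\bd$. It shows that $(T_wf^x)_\theta(e)$ is the number of $(w,\theta)$-good paths which start at $x$ and have last edge $e$. This proves (ii).

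For (iii), fix $x$ and form a new graph. Its vertices are the flipclasses of paths starting at $x$, including the empty path. For each such class, represented by a path $\gamma$, and each edge $e$ leaving the endpoint of $\gamma$, draw an edge with label $\la(e)$ from the class of $\gamma$ to the class of $\gamma e$. This graph is finite and acyclic, and it inherits (F1) and (F2). Its paths from the empty class to a given class correspond bijectively to the members of that class, compatibly with labels and flips. So (iii) follows from (i) and (ii) for the new graph.

It remains to prove (iv). Let $\Gamma$ be the Bruhat graph of an interval, and let $X_0$ be the finite set of points $\beta/\hgt(\beta)$, where $\beta$ is a label of $\Gamma$. Choose a linear map from the span of the roots to $\R^2$ which is injective on $X_0$ and takes non-collinear triples of $X_0$ to non-collinear triples. Such maps form a dense open set. Replace each label $\beta$ by the image of $\beta/\hgt(\beta)$.

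\begin{proposition}\label{bruhat}
This is a flip labelling of $\Gamma$, and $H=\tR$. It is also a flip labelling of the graph obtained by reversing all edges.
\end{proposition}

\begin{proof}
The labels lying on a line of $\R^2$ come from collinear points of $X_0$, arranged in the same order. So it suffices to check (F1) and (F2) before projecting. Condition (F1) is immediate from \eqref{sep}.

The labels of a path of length two span a plane. By (D1) we may check (F2) in the corresponding dihedral group $W'$. Let its order be $2m\le\infty$, and let $\alpha,\alpha'$ be its simple roots. Number its elements by integers $j$ with $-m<j\le m$. Here $|j|$ is the length, and $j>0$ means that a reduced word begins with $s_\alpha$. There is an edge $j\to k$ exactly when $|k|-|j|$ is positive and odd.

Denote the root of this edge by the half-integer $(j+k)/2$, taken modulo $m$ if $m$ is finite. Along the segment from $\alpha$ to $\alpha'$, the normalized positive roots appear in the order
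\[
\tfrac12,\ \tfrac32,\ \tfrac52,\ \dots,\ -\tfrac52,\ -\tfrac32,\ -\tfrac12 .
\]
Let $0<j<m$. The incoming labels at $j$ are the first $j$ roots, and the incoming labels at $-j$ are the last $j$ roots. At either vertex the remaining roots are the outgoing labels.

We let the flip exchange the paths $i\to j\to k$ and $i\to-j\to k$. Both paths stay in the given Bruhat interval, since they have the same endpoints. The path through $j$ is increasing and the path through $-j$ is decreasing. Their second labels are $(k+j)/2$ and $(k-j)/2$. These have the same sign and absolute value less than $m$, so $(k-j)/2$ comes first. This proves (F2). Their first labels are $(i+j)/2$ and $(i-j)/2$, which come in this order because $|i|<j<m$. This proves (F2) for the reversed graph.

Finally, for a non-critical $\theta$ the order $\prec_\theta$ is the restriction of a reflection order. Hence $H=\tR$ by (D2).
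\end{proof}

The Main Theorem is proved.

\begin{remark}
Let $E_\theta$ be the Koszul algebra of $\prec_\theta$-increasing paths, so that $E_\theta^!=E_{\theta+\pi}$. A nonnegative family $f$ defines the Koszul modules $\bigoplus_e(eE_\theta)^{\oplus f_\theta(e)}$, shifted to start in degree $0$. They have Hilbert series $h_\theta(f)$, and $C$ is their truncation. Proposition~\ref{pos} takes the place of the surjection $N^!\to N$ in Proposition~\ref{selfdual}.
\end{remark}

\begin{example}
In Example~\ref{ex1}, label the edges by the exchanged values, ordered lexicographically. Two of the ten paths are increasing, and three have descent word $\ba\bb$. Of these three, only the path with labels $(12),(23),(14)$ is $\bd$-good. The flip of its first two edges has labels $(23),(13)$, and $(13)\prec(14)\prec(23)$. So this flipclass contributes $2\bc^2+\bd$.
\end{example}

\section{Applications of the main result}\label{s5}

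In this section $W$ is an arbitrary Coxeter group. Inequalities between polynomials are meant coefficientwise, in the variables $\bc,\bd$ or $t$.

\subsection{Descents and subintervals}

For a word $\mathbf m$ in $\ba,\bb$, let $\operatorname{Alt}(\mathbf m)$ be the set of $i$ such that its letters in positions $i$ and $i+1$ differ.

\begin{corollary}
Let $x<y$, and let $\mathbf m,\mathbf m'$ be words of the same length with $\operatorname{Alt}(\mathbf m)\subseteq\operatorname{Alt}(\mathbf m')$. For any reflection order, there are at least as many Bruhat paths from $x$ to $y$ with descent word $\mathbf m'$ as with descent word $\mathbf m$. In particular, among paths of a given length, the alternating words are the most frequent.
\end{corollary}

\begin{proof}
Consider a $\bc\bd$-monomial of the same degree as $\mathbf m$. It contains $\mathbf m$ once if every $\bd$ starts at a position in $\operatorname{Alt}(\mathbf m)$, and does not contain it otherwise. Now apply Theorem~\ref{main}.
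\end{proof}

\begin{corollary}
If $x\le x'<y'\le y$, then
\[
\Psi_{x,y}\ \ge\ \bc^{\,\ell(x')-\ell(x)}\;\Psi_{x',y'}\;\bc^{\,\ell(y)-\ell(y')}.
\]
\end{corollary}

\begin{proof}
Let $x<z$ and let $z\to y$ be an edge. Choose the projection in Proposition~\ref{bruhat} with first coordinate close to the function $\beta\mapsto\hgt(z^{-1}\beta)$. By \eqref{sep}, all incoming labels at $z$ then precede all outgoing ones in the order $\prec_0$. So every $(w,0)$-good path from $x$ to $z$ extends to a $(w\bc,0)$-good path from $x$ to $y$. Together with nonnegativity, this gives $\Psi_{x,y}\ge\Psi_{x,z}\bc$.

Reversing all edges reverses the $\bc\bd$-monomials. So the same argument gives $\Psi_{x,y}\ge\bc\Psi_{z,y}$ for an edge $x\to z$ with $z<y$. Apply these two inequalities along saturated chains.
\end{proof}

\subsection{An upper bound for lower intervals}

Let $\Phi_n$ be the $\bc\bd$-index of the Boolean lattice of rank $n$. The sum of its coefficients is the number of alternating permutations of $n$ letters \cite{St}. Let $\omega\colon\Z\langle\bc,\bd\rangle\to\Z[t]$ be the ring homomorphism with $\omega(\bc)=t$ and $\omega(\bd)=1$. The next statement extends Reading's bound for the part of top degree \cite{Re} to the complete $\bc\bd$-index; compare \cite{Bi}.

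\begin{proposition}
For every $y\ne1$ in $W$ we have $\omega(\Psi_{1,y})\le\omega(\Phi_{\ell(y)})$. Equality holds when $y$ is a product of distinct simple reflections.
\end{proposition}

\begin{proof}
We first derive a version of Reading's recursion. Fix $s\in S$, and let $\sigma$ be the permutation matrix of $z\mapsto zs$. Let $\epsilon$ be the diagonal matrix with entry $1$ if $zs>z$ and $-1$ if $zs<z$. The standard recursion for $\tR$-polynomials \cite[Chapter 5]{BjB} says that
\[
\tR\sigma-\sigma\tR=\tfrac u2\big(\epsilon\tR+\tR\epsilon\big).
\]
Hence $[\rho,\sigma]=\epsilon+\frac12(\ba-\bb)(\epsilon\rho+\rho\epsilon)$. By \eqref{psi} and the Leibniz rule,
\[
[\Psi,\sigma]=(1+\Psi\bb)[\rho,\sigma](1+\bb\Psi)
=\epsilon+\tfrac12\big(\epsilon\bc\Psi+\Psi\bc\epsilon+\Psi\epsilon\bd\Psi\big).
\]
In the second equality we used $\rho(1+\bb\Psi)=(1+\Psi\bb)\rho=\Psi$.

Let $\partial$ be the derivation with $\partial\ba=\partial\bb=\bd$. Then $\partial\bc=2\bd$ and $\partial\bd=\bc\bd+\bd\bc$. Cutting paths at an inner vertex gives $\Psi\bd\Psi=\partial\Psi$. For $y\ne1$ with $ys>y$, the $(1,y)$-entry of the formula for $[\Psi,\sigma]$ therefore reads
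\[
\Psi_{1,ys}=\tfrac12\big(\bc\Psi_{1,y}+\Psi_{1,y}\bc+\partial\Psi_{1,y}\big)
+\Psi_{s,y}-\sum_{z:\ zs<z}\Psi_{1,z}\,\bd\,\Psi_{z,y}.
\]
Apply $\omega$. The term $z=s$ of the sum cancels $\omega(\Psi_{s,y})$. The other terms of the sum are nonnegative by Theorem~\ref{main}.

Put $n=\ell(y)-1$. Suppose that a monomial $w$ of $\Psi_{1,y}$ has $i$ letters $\bc$ and $j$ letters $\bd$. Then $i\equiv n\pmod2$ and $j\le(n-i)/2$, and
\[
\tfrac12\,\omega(\bc w+w\bc+\partial w)=(1+j)t^{i+1}+it^{i-1}.
\]
Define a linear operator $G_n$ on polynomials of degree at most $n$ by
\[
G_n(t^i)=\big(1+\tfrac{n-i}2\big)t^{i+1}+it^{i-1}.
\]
It preserves coefficientwise inequalities. Using nonnegativity once more, we get $\omega(\Psi_{1,ys})\le G_n\,\omega(\Psi_{1,y})$.

If $ys$ is a product of distinct simple reflections, then $[1,ys]$ is Boolean and all its Bruhat edges are covering relations. Moreover, no $z\le y$ has $zs<z$. So equality holds in this case, and $\omega(\Phi_{n+2})=G_n\,\omega(\Phi_{n+1})$. The proposition follows by induction on the length, starting from $\Psi_{1,s}=\Phi_1=1$.
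\end{proof}

\subsection{Chow polynomials of Bruhat intervals}

Let $R_{x,y}(t)=t^{l/2}\tR_{x,y}(t^{1/2}-t^{-1/2})$, where $l=\ell(y)-\ell(x)$, be the usual $R$-polynomial. Ferroni, Matherne and Vecchi \cite{FMV} introduced the \emph{Chow polynomial}
\[
\mathsf H_{x,y}(t)=\sum_{x=z_0<\dots<z_k=y}\ \prod_{i=1}^k\frac{R_{z_{i-1},z_i}(t)}{t-1}.
\]
They observed that its $\gamma$-positivity would follow from the conjecture of Billera and Brenti. We recall the short argument.

\begin{corollary}
For all $x<y$, the polynomial $\mathsf H_{x,y}$ is $\gamma$-positive. That is, it is a linear combination of the polynomials $t^k(1+t)^{l-1-2k}$ with nonnegative integer coefficients.
\end{corollary}

\begin{proof}
By (D2), $R_{x,y}$ is the sum of $t^{(l-n)/2}(t-1)^n$ over the increasing paths from $x$ to $y$, where $n$ is the length of the path. As in \eqref{psi}, it follows that $\mathsf H_{x,y}$ is a sum over all paths from $x$ to $y$. A path of length $n$ contributes $t^{(l-n)/2}$ times its descent word evaluated at $\ba=t$, $\bb=1$. So a monomial of $\Psi_{x,y}$ with $i$ letters $\bc$ and $j$ letters $\bd$ contributes $2^jt^{(l-1-i)/2}(1+t)^i$ times its coefficient. This coefficient is nonnegative by Theorem~\ref{main}.
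\end{proof}

\end{document}
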